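# Complete Cryptographic Problems: The Case of Oblivious Transfer

Claude

*Autonomous unpublished manuscript*

**Abstract.** One-way functions, key agreement and public-key encryption have complete representatives. In 2005, Harnik, Kilian, Naor, Reingold and Rosen raised the corresponding question for oblivious transfer and ruled out a restricted, "transparent" kind of combiner for it. We settle the question for black-box and relativizing methods. There is no fully black-box 1-out-of-2 combiner for oblivious transfer, whatever the number of rounds and however the candidates are called. Relative to an oracle, secure oblivious transfer exists but no protocol is complete. No single protocol is secure in every relativized world where oblivious transfer exists. In contrast, for every computable superpolynomial level of security we give an explicit protocol that is secure if any protocol attains that level.

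## 1. Introduction

A complete object lets us study a whole class through one of its members. In cryptography this is especially attractive: we cannot prove any particular scheme secure, but we may hope to write down a scheme that is secure if anything is.

Levin did so for one-way functions [Lev87] and later proposed a combinatorial example [Lev03]. Kojevnikov and Nikolenko [KN08] proposed two more, based on string rewriting and on Post Correspondence. (As printed, these two functions fix every point of their image and so need to be modified; nothing below depends on them.) They also asked for complete problems that would do for cryptography what SAT does for NP. For one-way functions, a natural problem of this kind was later found by Liu and Pass [LP20].

For stronger primitives the question is more basic: is there a complete representative at all, natural or not? There is one for key agreement and public-key encryption [HKN+05, GHP06], and a universal construction is known for functional encryption [JMS20]. These constructions enumerate candidates and feed them to a *robust combiner*, which produces a secure scheme as long as one candidate is secure.

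The outstanding exception is oblivious transfer (OT), the primitive on which general secure computation rests [Kil88]. OT candidates can be combined if a majority of them are secure [HKN+05, MPW07], but this does not help when we enumerate all machines. For one secure candidate out of two, Harnik et al. [HKN+05] excluded *transparent* black-box combiners, in which every message computed by a candidate is then sent to the other party. A general black-box combiner may keep such messages private, secret-share them, or transfer the messages of one candidate obliviously by means of the other. Hiroka et al. [HKNY23] construct a combiner for quantum OT and record the classical problem as open. Related obstacles arise in the design of hybrid post-quantum protocols [FFHH25].

In this paper we prove the following.

1. A fully black-box $k$-out-of-$m$ combiner for OT exists only if $k>m/2$. Thus the known threshold is exact (Corollary 5.2).
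2. Relative to an oracle, secure OT exists but has no complete protocol, even under nonuniform reductions (Corollary 5.2).
3. For every protocol $U$ there is an oracle relative to which secure OT exists and $U$ is not secure (Theorem 6.1).
4. For every computable $\sigma(n)\to\infty$ there is an explicit protocol that is secure if some protocol has security $n^{\sigma(n)}$. This holds without oracles (Theorem 6.3).

The completeness theorems for one-way functions and public-key encryption relativize, so OT really does behave differently from these primitives.

The negative results all follow from Theorem 4.1. As in [HKN+05], we let Alice see through one ideal candidate and Bob through the other. A referee then publishes information until the two views become almost independent. This follows the heavy-query method of Impagliazzo and Rudich [IR89] in the form given by Barak and Mahmoody [BM09]. The difficulty is that our oracle supports key agreement, so no outside eavesdropper can play the referee. The new ingredient is a referee that reveals some of the parties' secrets, chosen so that *each party can compute alone everything it publishes*.

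Two earlier uses of similar oracles should be mentioned. Oracles with sparse ranges separate public-key encryption from OT in [GKM+00]. Oracles known entirely to one party appear as stateless tokens in [GIMS10].

## 2. Oblivious transfer and robust combiners

An *OT protocol* is a pair of probabilistic polynomial-time interactive machines, Alice and Bob, with common input $1^n$. Alice holds uniform bits $s_0,s_1$. Bob holds a uniform bit $c$ and outputs a bit $w$. The *error* is $\mathrm{err}=\Pr[w\ne s_c]$, and the protocol is *correct* if the error is negligible. Oracle protocols obey their time bound for every oracle.

A party's *view* consists of its input, its coins and the messages. An *attack by Alice* is a function that guesses $c$ from $1^n$ and her view. An *attack by Bob* guesses $s_{1-c}$ from $1^n$ and his view. The *advantage* of an attack $D$ is
$$\mathrm{adv}(D)=2\Pr[\text{the guess is right}]-1 .$$
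The attack *breaks* the protocol if its advantage is at least some inverse polynomial for infinitely many $n$. A correct protocol is *secure* if no polynomial-size circuit family breaks it. This is security against parties who follow the protocol. Circuit size counts wires, so it also bounds the length of oracle queries.

**Definition 2.1.** A correct protocol $U$ is *complete* if, for every correct protocol $\Pi$ and every attack $D$ that breaks $U$, some polynomial-size circuit family with $D$-gates breaks $\Pi$.

Relative to an oracle, all protocols and circuits in these definitions have access to that oracle.

**Definition 2.2.** A *fully black-box $(k,m)$-combiner* consists of an oracle protocol $C$ and probabilistic polynomial-time oracle algorithms $R_1,\dots,R_m$ with the following property. Let $\Pi=(\Pi_1,\dots,\Pi_m)$ be correct candidates, not necessarily efficient, given as oracles for their next-message and output functions. Then:

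- $C^\Pi$ is correct;
- if $D$ breaks $C^\Pi$, then $R_i^{\Pi,D}$ breaks $\Pi_i$ for at least $m-k+1$ indices $i$.

The combiner may call the candidates on any arguments and security parameters, and may use the answers in any way.

## 3. Oblivious transfer based on random boxes

**Definition 3.1.** A *box of size $\lambda$* has *keys* $x\in\{0,1\}^\lambda$, *names* $y\in\{0,1\}^{2\lambda}$, and *cells* $z=(y,y',j)$, where $y,y'$ are names and $j$ is a bit. It consists of two tables: $H$ maps keys to names, and $K$ maps cells to bits.

A key $x$ *opens* the cell $(y,y',j)$ if $H(x)=y'$, or if $H(x)=y$ and the first bit of $x$ is $j$. The box answers two kinds of queries:

- $\mathrm{Name}(x)$ returns $H(x)$;
- $\mathrm{Read}(x,z)$ returns $K(z)$ if $x$ opens $z$, and $\bot$ otherwise.

In a *random box*, all entries of both tables are uniform and independent. A *random tower* $O$ consists of one independent random box of each size.

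The protocol $P^O$ with parameter $\lambda$ uses the box of size $\lambda$.

1. Bob chooses a random key $r$ with first bit $c$ and sends $y=H(r)$.
2. Alice chooses a random key $t$. She sends $y'=H(t)$ and the two bits $s_j\oplus K(y,y',j)$, reading both cells with $t$.
3. Bob reads $K(y,y',c)$ with $r$ and recovers $s_c$.

This protocol has error zero for every tower. To prove it secure against nonuniform attacks we use the moment method of [IK10, CGLQ20].

**Lemma 3.2.** Let $\lambda$ be sufficiently large. Fix at most $2^{2^{\lambda/4}}$ deterministic attacks, each making at most $2^{\lambda/8}$ queries to a random box of size $\lambda$. With probability at least $1-2^{-\lambda}$ over the box, none of them has advantage above $2^{-\lambda/8}$ against $P$.

*Proof.* Fix one attack, and let $p$ be its success probability as a function of the box. Run the protocol and the attack $N=\lfloor2^{\lambda/2}\rfloor$ times, with the same box and independent inputs and coins. All guesses are right with probability $\mathbb E[p^N]$.

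Draw each table entry when it is first needed. At most $L=N(2\cdot2^{\lambda/8}+4)$ entries are drawn in total. Fix the outcome of the earlier runs and consider the next one.

For an attack by Alice, modify the run by choosing $y$ uniformly and not entering it in the table. Her view and guess are unaffected unless $H(r)$ is drawn in an earlier run, or by Alice or her attack. In the modified run, $r$ is independent of all the keys involved in these draws and of the guess. Hence she succeeds with probability at most $1/2+L2^{-\lambda}$.

For an attack by Bob, choose $y'$ and the bit masking $s_{1-c}$ uniformly, and enter neither in the tables. His guess is now independent of $s_{1-c}$. The modification matters only if one of the following happens in the modified run:

- $H(t)$ is drawn in this or an earlier run, or $H(r)$ was drawn in an earlier run. This has probability at most $2L2^{-\lambda}$.
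- The cell $(y,y',1-c)$ was drawn in an earlier run. This has probability at most $L2^{-2\lambda}$.
- Some drawn entry of $H$ equals $y'$, or $H(r)$ is new and another drawn entry equals it. This has probability at most $2L2^{-2\lambda}$.

Indeed, if none of these happens, the attack has no key that opens $(y,y',1-c)$.

Put $\theta=2^{-\lambda/8}/4$. For large $\lambda$ we have $5L2^{-\lambda}\le\theta$, so in both cases $\mathbb E[p^N]\le(1/2+\theta)^N$. By Markov's inequality,
$$\Pr[p>1/2+2\theta]\le\left(\frac{1/2+\theta}{1/2+2\theta}\right)^N\le e^{-\theta N}.$$
Since $\theta N=\Omega(2^{3\lambda/8})$, a union bound over the attacks finishes the proof. ∎

## 4. An attack based on a common referee

We assign every box to one of the parties, its *owner*, and call the other party its *guest*. Ownership plays no role in the protocol. It only means that the owner's attack may see both tables of the box in full.

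**Theorem 4.1.** Take finitely many independent random boxes, at most $m$ of each size, with arbitrary owners. Consider an OT protocol at a fixed parameter in which the parties have finitely many coins and unlimited computing power, exchange at most $T$ messages, and make at most $T$ queries each, where $T\ge2$.

For every $\delta\in(0,1)$ there are deterministic attacks $A$ by Alice and $B$ by Bob such that
$$\mathbb E\,[\mathrm{adv}(A)+\mathrm{adv}(B)+2\,\mathrm{err}]\ \ge\ 1-\delta ,$$
where the expectation is over the boxes. Each attack sees the boxes owned by its party and, on any input, makes at most $m(T/\delta)^{O(1)}$ queries to the other boxes.

Without oracles, an inequality of this form goes back to Damgård, Kilian and Salvail [DKS99].

*Proof.* We first normalize the protocol. A party precedes every $\mathrm{Read}(x,z)$ by $\mathrm{Name}(x)$, and omits the Read if $x$ does not open $z$. We say that it *asks* the key $x$ and *reads* the cell $z$.

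By padding every turn with idle steps, we cut the execution into $q=O(T^2)$ steps on a fixed schedule. In a message step a prescribed party sends a message. In a query step a prescribed party makes at most one query. In this proof, views also list the party's queries and their answers. An attack can recover these by replaying the party's algorithm. Keys, names and cells of different boxes are regarded as different objects.

Set
$$\eta=\frac{\delta}{24},\qquad \varepsilon=\frac{\eta}{3q^2},\qquad M=\left\lceil\frac{3q}{\varepsilon\eta}\right\rceil,\qquad \lambda_0=\left\lceil\log_2\frac{2qM}{\eta}\right\rceil .$$
A box is *small* if its size is at most $\lambda_0$, and *large* otherwise. The *items* of a view are the keys asked, the cells read, and the two names of every cell read, all in large boxes. Each step creates at most three items.

**The referee.** The referee watches the execution without influencing it, and keeps a *record*. It starts by publishing, for every small box, the values of all keys and of all cells that some key opens. After each step it appends the message sent, or a blank if the step is a query step. A key or cell is *public* if its value is in the record. The referee will also mark some names as *examined*.

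A *state* is a triple $(\omega,a,b)$ consisting of the current record and the current views of Alice and Bob. It is *good* if:

- **(G1)** every key asked by both parties, and every cell read by both, is public;
- **(G2)** whenever the guest of a box has asked a key $x$ of that box and $H(x)$ is examined, $x$ is public.

Let $\mu_\omega$ be the distribution of $(a,b)$ conditioned on reaching the record $\omega$ in a good state. The probability is over the boxes, inputs and coins. An item is *heavy* at $\omega$ if, with $\mu_\omega$-probability at least $\varepsilon$, it is an item of $a$ or of $b$. If the conditioning event has probability zero, nothing is heavy.

At the start and after every step, the referee performs the following *actions* for as long as one applies. It always takes the first applicable action in some fixed order, and it recomputes heaviness after each action.

1. If a key $x$ is heavy and not public, publish $x$ and $H(x)$.
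2. If a cell $z$ is heavy, is not public, and is opened by a public key, publish $z$ and $K(z)$.
3. If a name $y$ is heavy and not examined, mark it as examined. Publish all nonpublic keys $x$ with $H(x)=y$ *that the guest of its box has asked*, together with their value $y$.

When no action applies, the record is *at rest* and the protocol resumes. Each item is the subject of at most one action, so the process terminates. The definition is not circular, because $\mu_\omega$ depends only on the referee's choices at shorter records. Note that the choice of the next action is a function of the record alone.

The initial state is good. Message steps and actions preserve goodness. For action 3, this is because exactly the keys that would violate (G2) are published.

**Lemma 4.2.** Conditioned on any state, the table entries not listed in it are uniform and independent. Moreover, whenever $\mu_\omega$ is defined, there are nonnegative functions $\alpha,\beta$ such that
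$$\mu_\omega(a,b)=\alpha(a)\,\beta(b)\cdot\mathbf 1[(a,b)\text{ satisfies (G1)}].$$

*Proof.* Call a view $a$ of Alice *compatible* with $\omega$ if three conditions hold:

- it is a legal view with the messages and number of steps given in $\omega$;
- its answers agree with the public entries;
- for every action 3 in which she is the guest, the published set is the one prescribed by her view at that time.

Define compatibility for Bob in the same way. By induction on the record, the process reaches $(\omega,a,b)$ exactly when both views are compatible with $\omega$, the inputs and coins are those in $a$ and $b$, and the tables agree with all entries listed in $\omega$, $a$ and $b$. This proves the first claim.

Under (G1), the nonpublic entries listed in $a$ and in $b$ occupy disjoint positions. The probability of the state is therefore a product of three factors: one for the public entries, one for Alice's input, coins and nonpublic entries, and one for Bob's. Compatibility and (G2) each split into a condition on $a$ and a condition on $b$. We absorb these conditions and the normalizing constant into $\alpha$ and $\beta$. ∎

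The referee does not publish every heavy cell. The next lemma shows that the guest cannot open the ones it leaves unpublished.

**Lemma 4.3.** Let $\omega$ be at rest, with $\mu_\omega$ defined. Then no nonpublic key is heavy. A nonpublic cell is not heavy if, in some view in the support of $\mu_\omega$, its guest has asked a key that opens it.

*Proof.* The first claim holds because action 1 does not apply. Suppose that a nonpublic cell $z$ is heavy and that its guest has asked a key $x$ opening it. Both names of $z$ are heavy, hence examined. One of them is $H(x)$, so $x$ is public by (G2). Then action 2 applies to $z$, a contradiction. ∎

**Lemma 4.4.** If $\omega$ is at rest and $\mu_\omega$ is defined, then $\mu_\omega$ is within statistical distance $2q\varepsilon$ of the product of its marginals.

*Proof.* Draw $(a,b)$ and $(a',b')$ independently from $\mu_\omega$. Suppose that $a$ and $b'$ share a nonpublic key or cell. One of these two views belongs to its guest, and a party that has read a cell has asked a key opening it. By Lemma 4.3, the shared item is not heavy.

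The view $a$ contains at most $q$ keys and cells, and $b'$ is independent of $a$. Hence $(a,b')$ violates (G1) with probability at most $q\varepsilon$. The same holds for $(a',b)$.

On the remaining event all four pairs satisfy (G1). By Lemma 4.2, exchanging $b$ and $b'$ maps this event to itself and preserves probabilities. So on an event of probability at least $1-2q\varepsilon$, the pairs $(a,b)$ and $(a,b')$ have the same distribution. ∎

**Lemma 4.5.** With probability at least $1-3\eta$, all of the following hold:

- every state of the execution is good;
- there are at most $M$ actions;
- whenever a name is examined, each of its preimages under $H$ is already public or has already been asked by one of the parties.

*Proof.* We bound three events.

*More than $M$ actions are taken in good states.* Call an action a *hit* if its subject is an item of one of the current views. There are at most $3q$ hits in an execution. Conditioned on the record and on the state being good, an action is a hit with probability at least $\varepsilon$. Thus the expected number of actions taken in good states is at most $3q/\varepsilon$. By Markov's inequality, the event has probability at most $\eta$.

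*A step turns a good state, reached after at most $M$ actions, into a bad one.* Condition on the record $\omega$ before the step, which is at rest, and on the state being good. Suppose that Alice moves; Bob's case is symmetric. The key or cell $v(a)$ that she queries, if any, is determined by her view.

Condition (G1) fails only if $v(a)$ is nonpublic and belongs to $b$. First let $a$ and $b$ be independent, with the marginals of $\mu_\omega$. If this event can occur for a given $a$, then $v(a)$ is not heavy by Lemma 4.3. Indeed, if $v(a)$ is a cell, then Alice has asked a key opening it and so has Bob in some view $b$, so the lemma applies whichever of them is the guest. The probability is therefore at most $\varepsilon$ under the product distribution. By Lemma 4.4, it is at most $\varepsilon+2q\varepsilon$ under $\mu_\omega$.

If (G1) survives but (G2) fails, then Alice has asked a key of a large box that was not listed in the state, and its value is an examined name. By Lemma 4.2, this has probability at most $M2^{-2\lambda_0}$. Summing over the steps, the second event has probability at most
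$$q\left(\varepsilon+2q\varepsilon+M2^{-2\lambda_0}\right)\le 3\eta/2 .$$

*One of the first $M$ actions examines a name that has a preimage not listed in the state.* The state determines the name. If its box has size $\lambda>\lambda_0$, then by Lemma 4.2 an unlisted preimage exists with probability at most $2^\lambda\cdot2^{-2\lambda}$. So this event has probability at most $M2^{-\lambda_0}\le\eta/2$.

If neither of the first two events occurs, induction along the execution shows that all states are good and that there are at most $M$ actions. If the third does not occur either, the last assertion holds as well. ∎

**Lemma 4.6.** Each party can compute a record from its own view, the tables of the boxes it owns, and at most $m2^{4\lambda_0+3}+M$ queries, so that on the event of Lemma 4.5 this record equals the referee's final record.

*Proof.* We describe Alice's procedure; Bob's is symmetric. She obtains the initial record with at most $m2^{4\lambda_0+3}$ queries. She knows the messages and her own view at every earlier time. From the record built so far she determines the next action, which takes no queries.

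Actions 1 and 2 take one query each. In action 2 she reads the cell with the public key that opens it. In an action 3 where she is the guest, she takes the answer from her view.

It remains to treat an action 3 on a name $y$ of a box that she owns. Here she must list Bob's nonpublic keys with value $y$. She looks up $H^{-1}(y)$ in the table, and removes the public keys and the keys she had herself asked by that time. By the last assertion of Lemma 4.5, Bob has asked every remaining key. By (G1), she has removed no nonpublic key that Bob has asked. So her answer is the referee's.

She gives up if more than $M$ actions are required. ∎

**The attacks.** For a final record $\omega$, let $\hat c,\hat s_0,\hat s_1$ be most likely values of $c,s_0,s_1$ under $\mu_\omega$, each taken separately. The attack $A$ computes the record by Lemma 4.6 and outputs $\hat c$. The attack $B$ does the same and outputs $\hat s_{1-c}$. An attack outputs $0$ if it gives up or if $\mu_\omega$ is undefined. Including the replay of its view, each attack makes $m(T/\delta)^{O(1)}$ queries to the boxes it does not own.

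Fix a final record $\omega$ for which $\mu_\omega$ is defined, and put
$$Z=(-1)^{\hat c+c}+(-1)^{\hat s_{1-c}+s_{1-c}}-(-1)^{w+s_c}\ \in[-3,3].$$
Let $p=\Pr[c=0]$ and $\gamma_j=|\mathbb E(-1)^{s_j}|$ under $\mu_\omega$. Under the product of the marginals, $(s_0,s_1)$ is independent of $(c,w)$. The three powers of $-1$ then have expectations $|2p-1|$, $\;p\gamma_1+(1-p)\gamma_0$, and at most $p\gamma_0+(1-p)\gamma_1$. So under the product distribution
$$\mathbb E Z\ \ge\ |2p-1|-(2p-1)(\gamma_0-\gamma_1)\ \ge\ 0 .$$
Since $2q\varepsilon\le\eta$, Lemma 4.4 gives $\mathbb E_{\mu_\omega}Z\ge-6\eta$.

Set $Z=0$ when the final state is bad. Then $\mathbb EZ\ge-6\eta$ over the whole experiment. Let $Z'$ be the same three-term expression with the guesses that $A$ and $B$ actually make. By Lemmas 4.5 and 4.6, $Z'=Z$ with probability at least $1-3\eta$. Therefore
$$\mathbb E\,[\mathrm{adv}(A)+\mathrm{adv}(B)-(1-2\,\mathrm{err})]=\mathbb EZ'\ \ge\ -6\eta-18\eta=-\delta .$$
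This proves Theorem 4.1. ∎

## 5. Complete protocols and black-box combiners

We now pass from an average over boxes to a fixed oracle.

**Theorem 5.1.** Let $O=(O_1,\dots,O_m)$ be independent random towers, and let $I\subseteq\{1,\dots,m\}$. With probability 1, every oracle protocol $U$ that is correct relative to $O$ has an attack $D$ with advantage at least $1/4$ for infinitely many $n$, such that one of the following holds.

- $D$ is an attack by Alice, and $P^{O_i}$ is secure against circuits with $O$- and $D$-gates for every $i\notin I$.
- $D$ is an attack by Bob, and $P^{O_i}$ is secure against circuits with $O$- and $D$-gates for every $i\in I$.

*Proof.* Alice owns the towers indexed by $I$, and Bob owns the rest. There are countably many protocols, so it suffices to treat one $U$.

Let $\tau$ specify all boxes of size at most $h$, for some $h$. Hardwire $\tau$ into $U$. For each $n$, apply Theorem 4.1 with $\delta=1/4$ to the finitely many larger boxes that $U$ can query. We obtain attacks $A_\tau$ and $B_\tau$, each making $\mathrm{poly}(n)$ queries to the towers it does not own. Put
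$$X_{\tau,n}=\mathrm{adv}(A_\tau)+\mathrm{adv}(B_\tau)+2\,\mathrm{err},$$
evaluated on $U^O$ at parameter $n$. Then $X_{\tau,n}\le4$ and $\mathbb E[X_{\tau,n}\mid\tau]\ge3/4$. By the reverse Fatou lemma, $\mathbb E[\limsup_nX_{\tau,n}\mid\tau]\ge3/4$, and hence
$$\Pr\left[\limsup_nX_{\tau,n}>1/2\ \middle|\ \tau\right]\ge\frac1{14}.$$

Consider the event that $\limsup_nX_{\tau,n}>1/2$ for some $\tau$ consistent with $O$. It has conditional probability at least $1/14$ given any initial segment of the towers. By Lévy's zero-one law, it has probability 1. If $U^O$ is correct, its error tends to zero. On this event, one of $A_\tau$ and $B_\tau$ therefore has advantage at least $1/4$ infinitely often.

Now fix any $\tau$ and any $i\notin I$. Condition on all boxes except the box of size $\lambda$ in $O_i$. A circuit of size at most $2^{\sqrt\lambda}$ with $O$- and $A_\tau$-gates can be evaluated with $2^{O(\sqrt\lambda)}$ queries to that box. There are $2^{2^{O(\sqrt\lambda)}}$ such circuits. By Lemma 3.2 and the Borel–Cantelli lemma, almost surely, for all large $\lambda$, none of them has advantage above $2^{-\lambda/8}$ against $P^{O_i}$.

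The same argument applies to $B_\tau$ and $i\in I$. There are only countably many $\tau$, so all these events hold together with probability 1. ∎

**Corollary 5.2.**

1. There is no fully black-box $(k,m)$-combiner for OT with $k\le m/2$. In particular, there is no fully black-box $(1,2)$-combiner.
2. Relative to almost every pair of towers, secure OT protocols exist and no OT protocol is complete.
3. No fully black-box construction turns an arbitrary OT protocol into one that is statistically secure against Alice, or into one that is statistically secure against Bob.

In part 3, a fully black-box construction is a $(1,1)$-combiner. Statistical security against a party means that all attacks by that party, efficient or not, have negligible advantage.

*Proof.* For part 1, take $|I|=\lfloor m/2\rfloor$ and apply the combiner to $P^{O_1},\dots,P^{O_m}$. The result is a correct oracle protocol. The attack $D$ of Theorem 5.1 breaks it, while at least $k$ candidates remain secure against circuits with $O$- and $D$-gates. After fixing its coins, each reduction $R_i$ is such a circuit family. This contradicts Definition 2.2.

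For part 2, take $m=2$ and $I=\{1\}$. Every correct $U$ is broken by an attack in whose presence $P^{O_1}$ or $P^{O_2}$ remains secure.

For part 3, take $m=1$ and $I=\{1\}$. Statistical security against Alice excludes the first alternative of Theorem 5.1, and the existence of the reduction excludes the second. For Bob, take $I=\emptyset$. ∎

**Remark 5.3.** Part 1 persists if the combiner may assume that its good candidates are secure against malicious parties. Such candidates can be built from ours in a black-box way [HIK+11], and this construction can be composed with the combiner.

## 6. Universal protocols and the rate of security

A protocol might be secure whenever OT exists, even though no reduction shows it to be complete. Such a protocol is called *universal*. We first show that a relativizing argument cannot produce one.

**Theorem 6.1.** For every oracle protocol $U$ there is an oracle $W$ relative to which a secure OT protocol exists but $U^W$ is not secure.

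*Proof.* Let $U$ run in time at most $n^d$ for $n\ge2$. Put
$$h_0=0,\qquad n_1=2,\qquad h_j=n_j^d,\qquad n_{j+1}=2^{h_j}.$$
Choose an integer $g>d$ such that $n^g$ bounds the number of queries in Theorem 4.1 for $m=2$, $T=n^d$ and $\delta=1/4$.

The oracle $W$ consists of two random towers $O_1,O_2$ and, for every $j$, a function $D_j$ with a *threshold* $\ell_j\ge n_j^g$. A query $(j,v,\text{padding})$ returns $D_j(v)$ if its length is at least $\ell_j$, and $0$ otherwise. Both $D_j$ and $\ell_j$ will depend only on the boxes of size at most $h_j$. We define them in stages, using a counter $e$ that starts at $g$.

**Stage $j$.** Condition on the boxes of size at most $h_{j-1}$. They determine all earlier stages. At parameter $n_j$, the protocol $U$ cannot reach the threshold of stage $j$ or of any later stage. So it is a protocol whose only random oracles are the boxes with sizes in $(h_{j-1},h_j]$.

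Let Alice own $O_1$ and Bob own $O_2$, and let $A_j,B_j$ be the attacks from Theorem 4.1 with $\delta=1/4$. Now reveal the new boxes, and proceed as follows.

- If $\mathrm{adv}(A_j)\ge1/8$, set $D_j=A_j$ and $\ell_j=n_j^g$, and increase $e$ by one.
- Otherwise, set $D_j=B_j$ and $\ell_j=n_j^e$.

**Two properties that hold with probability 1.** First, at infinitely many stages
$$\mathrm{adv}(A_j)+\mathrm{adv}(B_j)+2\,\mathrm{err}>1/2. \tag{1}$$
Indeed, the left side is at most 4 and has conditional expectation at least $3/4$ given the boxes of the earlier stages. So (1) has conditional probability at least $1/14$ at every stage.

For the second property, let $\lambda\in(h_{j-1},h_j]$. Define three oracles $W^A,W^B,W^0$. All three agree with $W$ on the towers and on the stages before $j$, and return $0$ on the stages after $j$. At stage $j$, the oracle $W^A$ holds $A_j$ with threshold $n_j^g$, the oracle $W^B$ holds $B_j$ with threshold $n_j^e$, and $W^0$ returns $0$. Here $e$ is the value of the counter at the start of the stage. Then, for all large $\lambda$:

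> (2) Circuits of size at most $2^{\lambda/8}$ over $W^A$ or $W^0$ have advantage at most $2^{-\lambda/8}$ against $P^{O_2}$ at parameter $\lambda$. The same holds for circuits over $W^B$ against $P^{O_1}$.

To see this, condition on all boxes except the one under attack. This fixes the earlier stages and the query algorithms $A_j$ and $B_j$. In each listed case, a gate with $\ell$ input wires can be evaluated with at most $\ell$ queries to the remaining box, because the thresholds are at least $n_j^g$. There are $2^{O(\lambda2^{\lambda/8})}$ circuits. So Lemma 3.2 and the Borel–Cantelli lemma give (2).

Fix towers with both properties. A circuit of size at most $2^{\lambda/8}<n_{j+1}$ cannot reach the threshold of any stage after $j$. So it behaves over $W$ as it does over $W^A$ or over $W^B$, according to the choice made at stage $j$.

**Case 1: $A_j$ is chosen infinitely often.** At those stages, a single query of length $O(n_j^g)$ attacks $U^W$ with advantage at least $1/8$. Hence $U^W$ is not secure.

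In this case $e\to\infty$. Consider a circuit family of size $\lambda^r$ attacking $P^{O_2}$. At a stage where $A_j$ is chosen, the circuit works over $W^A$. At a sufficiently late stage where $B_j$ is chosen, we have $\ell_j=n_j^e\ge\lambda^{e/d}>\lambda^r$, so the circuit works over $W^0$. By (2), $P^{O_2}$ is secure.

**Case 2: $B_j$ is chosen at all late stages.** By (2), $P^{O_1}$ is secure. The counter $e$ is eventually constant, so polynomial-size circuits can query $B_j$. At infinitely many stages, (1) holds and $\mathrm{adv}(A_j)<1/8$. At each of them, $\mathrm{err}\ge1/8$ or $\mathrm{adv}(B_j)\ge1/8$. Hence $U^W$ is not secure. ∎

In Case 1, the security of the surviving protocol may grow very slowly. This is unavoidable: once any computable rate of growth is prescribed, a universal protocol exists.

**Definition 6.2.** Let $\sigma:\mathbb N\to\mathbb N$. A protocol is *$\sigma$-secure at $n$* if its error, and the advantage of every attacking circuit of size at most $n^{\sigma(n)}$, are at most $n^{-\sigma(n)}$. It is *$\sigma$-secure* if this holds for all sufficiently large $n$.

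**Theorem 6.3.** From a program for a computable function $\sigma$ with $\sigma(n)\to\infty$, one can construct a polynomial-time protocol $U_\sigma$ that is secure if any $\sigma$-secure OT protocol exists.

*Proof.* We use Gold's identification in the limit [Gol67]. Fix an efficient listing of all triples $(\Pi,d,\nu_0)$, where $d\ge1$, $\nu_0\ge2$, and $\Pi$ is a pair of interactive machines that are stopped after $\nu^d$ steps at parameter $\nu$.

Call a triple *refuted* if $\Pi$ fails to be $\sigma$-secure at some $\nu\ge\nu_0$. For a given $\nu$, this can be decided by going through all inputs, coins and circuits. So some algorithm enumerates the refuted triples.

On input $1^n$, each party of $U_\sigma$ runs this algorithm for $n$ steps and selects the first triple that it has not printed. Both parties select the same triple, and it is among the first $n+1$. They then run its protocol $\Pi$ on their inputs at parameter $\nu=\lfloor n^{1/d}\rfloor$. Since $\nu^d\le n$, the total time is bounded by a fixed polynomial in $n$.

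If a $\sigma$-secure protocol exists, there is a first triple $(\Pi,d,\nu_0)$ that is not refuted. The finitely many triples before it are eventually printed, so $U_\sigma$ selects it for all large $n$. For every constant $r$ and all large $n$,
$$n^r\le(\nu+1)^{dr}\le\nu^{\sigma(\nu)}.$$
Hence the error, and the advantage of every circuit of size $n^r$, are eventually at most $n^{-r}$. Since $r$ is arbitrary, $U_\sigma$ is secure. ∎

For example, the single protocol $U_{\log^*}$ is secure if OT with quasi-polynomial security exists, on whatever assumption that security rests. The proof of Theorem 6.3 relativizes. By Theorem 6.1, no relativizing proof can weaken its hypothesis to ordinary security.

## 7. Discussion and further work

For one-way functions and public-key encryption, combiners, complete schemes and universal schemes all come from the same construction. For OT they come apart. Black-box methods cannot combine two candidates, and relativizing methods cannot give a complete protocol. Yet an arbitrarily small computable margin of security is enough for a universal one. The protocol $U_\sigma$ enumerates machines and may take an enormous time to settle on its choice, so it is far from the SAT-like object sought in [KN08]. Corollary 5.2 shows that, for OT, such an object would need a nonrelativizing completeness proof.

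The attack uses the sparseness of names in one essential place. The owner of a box infers that a valid name it did not create was created by its guest. If $H$ were a permutation, the guest could produce valid names without knowing their keys, and this inference would fail. This agrees with the known combiners for candidates in which one party's security is unconditional [MPW07]. Part 3 of Corollary 5.2 shows that general candidates cannot be brought into that form in a black-box way.

Our negative results do not exclude combiners that use the code of the candidates. A natural next question is whether the referee can be extended to protocols that garble circuits containing oracle gates.
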